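# Maximal orthogonal subcategories of infinite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for the existence of maximal 1-orthogonal (2-cluster tilting) subcategories, for self-injective algebras with finite $\tau_2$-orbits over countable fields. Using it, we construct finite-dimensional algebras with continuum many such subcategories, each having infinitely many indecomposable objects. This answers Iyama's finiteness question negatively.

## 1. Introduction

Let $\Lambda$ be a finite-dimensional algebra. A functorially finite subcategory $\mathcal C\subseteq\operatorname{mod}\Lambda$ is *maximal $(d-1)$-orthogonal*, or *$d$-cluster tilting*, if
$$\mathcal C=\{X:\operatorname{Ext}^i(\mathcal C,X)=0\text{ for }0<i<d\}=\{X:\operatorname{Ext}^i(X,\mathcal C)=0\text{ for }0<i<d\}.$$
Iyama proved that every indecomposable non-projective object of $\mathcal C$ ends a $d$-almost split sequence [I1, 3.3.1]. This theorem presupposes $\mathcal C$. He solved the existence problem for representation-finite self-injective algebras of classical type [I1, 4.2.2].

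**Previous results.** The theory has since been extended to dualizing varieties [IJ]. Cluster tilting modules have been constructed for Dynkin preprojective algebras [GLS] and for many orbit algebras of repetitive algebras [DI], [CDIM]. An existence criterion is known for triangulated categories with finitely many indecomposables [BHH].

For $d=1$ the theory applies to algebras of infinite type. For $d\ge2$, every previously known $\mathcal C\subseteq\operatorname{mod}\Lambda$ has finitely many indecomposables, as far as I know. Iyama asked whether this is always so [I2], [I3]. Equivalent forms of this open question are given in [EN], [DN] and [FN].

**New results.** Put $\tau_2=\tau\Omega$. A module $X$ is *rigid* if $\operatorname{Ext}^1(X,X)=0$. For self-injective $\Lambda$, call $X$ *stable* if $\tau_2X\in\operatorname{add}X$ in $\underline{\operatorname{mod}}\,\Lambda$.

**Theorem A.** *Let $\Lambda$ be a self-injective algebra over a finite or countable field, and suppose that all $\tau_2$-orbits are finite. The following are equivalent.*

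1. *$\operatorname{mod}\Lambda$ has a maximal 1-orthogonal subcategory.*
2. *Every stable rigid module lies in such a subcategory.*
3. *Every stable non-rigid module $N$ has a self-extension whose pullback along some map $R\to N$, with $R$ stable and rigid, does not split.*

**Theorem B.** *Let $k$ be a field algebraic over its prime field, for example a finite field, $\overline{\mathbb F}_p$, $\mathbb Q$ or $\overline{\mathbb Q}$. There is a finite-dimensional self-injective $k$-algebra $\Lambda$ such that $\operatorname{mod}\Lambda$ has $2^{\aleph_0}$ maximal 1-orthogonal subcategories. Each has infinitely many indecomposable objects, and hence infinitely many 2-almost split sequences with indecomposable end terms.*

For $d=2$ over these fields, the two theorems carry the existence theory of [I1] from finite to infinite type. I make no claim for $d\ge3$ or for uncountable fields.

Section 2 proves Theorem A. Sections 3 and 4 show that arbitrary linear data over a prime field can be encoded in rigid modules. Section 5 defines $\Lambda$, Section 6 verifies condition (3) for it, and Section 7 proves Theorem B.

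Throughout, $gf$ means $f$ followed by $g$, and $D$ is the vector space dual.

## 2. The existence criterion

Let $\mathcal T$ be a Hom-finite Krull–Schmidt triangulated category with Serre functor $\mathbb S$. Put $F=\mathbb S[-2]$ and assume that all $F$-orbits of isomorphism classes are finite. These hypotheses are self-dual. For $\mathcal T=\underline{\operatorname{mod}}\,\Lambda$ we have $F=\tau_2$.

Write $\operatorname{Ext}^1(X,Y)=\operatorname{Hom}(X,Y[1])$, and call $X$ *stable* if $FX\in\operatorname{add}X$. Every object is a summand of a stable object. Serre duality gives $\operatorname{Ext}^1(X,Y)\cong D\operatorname{Ext}^1(Y,FX)$. So for stable $X$, we have $\operatorname{Ext}^1(X,Y)=0$ if and only if $\operatorname{Ext}^1(Y,X)=0$.

In this section $N$ is stable, and $R$ is stable and rigid. Put
$$\mathcal K_R(N)=\{\xi\in\operatorname{Ext}^1(N,N):\xi f=0\text{ for all }f:R\to N\}.$$
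Let $\mathcal I_R(N)\subseteq\mathcal K_R(N)$ consist of the maps that factor through $\operatorname{add}R[1]$. Call $N$ *detected* if $\mathcal K_R(N)\ne\operatorname{Ext}^1(N,N)$ for some stable rigid $R$. Call an object *bad* if it is stable, non-rigid and not detected.

Since $\operatorname{add}\mathbb SX=\operatorname{add}X[2]$ for stable $X$, Serre duality gives two facts.

* **(D1)** $\xi\in\mathcal K_R(N)$ if and only if $g\xi=0$ for all $g:N[1]\to R[2]$.
* **(D2)** If $0\ne\xi\in\operatorname{Ext}^1(N,N)$, then $\eta[1]\xi\ne0$ for some $\eta\in\operatorname{Ext}^1(N,N)$.

Complete a minimal right $\operatorname{add}R$-approximation $f$ to a triangle
$$N'\xrightarrow{u}R_0\xrightarrow{f}N\xrightarrow{\delta}N'[1],$$
and write $\Omega_RN=N'$. The next lemma refines the usual Bongartz completion argument (compare [GLS] and [SvR, Appendix A]).

**Lemma 2.1.** *The object $N'$ is stable, $\operatorname{Ext}^1(R,N')=0=\operatorname{Ext}^1(N',R)$, and*
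$$\operatorname{Ext}^1(N',N')\cong\mathcal K_R(N)/\mathcal I_R(N).$$
*Dually, the cone $N''$ of a minimal left $\operatorname{add}R$-approximation of $N$ is stable, has no extensions with $R$ in either direction, and satisfies*
$$\operatorname{Ext}^1(N'',N'')\cong\frac{\{\xi:N\to N[1]\mid g[1]\xi=0\text{ for all }g:N\to R\}}{\{\xi\text{ factoring through }\operatorname{add}R\}}.$$

*Proof.* Minimal approximations are additive and commute with $F$, so $N'$ is stable. Applying $\operatorname{Hom}(R,-)$ gives $\operatorname{Ext}^1(R,N')=0$, and hence $\operatorname{Ext}^1(N',R)=0$.

Therefore $h\mapsto\delta h$ maps $\operatorname{Hom}(N',N)$ onto $\operatorname{Ext}^1(N',N')$. Its kernel $J$ consists of the maps that factor through $\operatorname{add}R$.

The map $h\mapsto h[1]\delta$ has image $\mathcal K_R(N)$, and its kernel lies in $J$. It sends $J$ onto $\mathcal I_R(N)$, because every map from $N$ to $\operatorname{add}R[1]$ factors through $\delta$. This gives the formula. The second statement is the first in $\mathcal T^{\rm op}$. ∎

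**Lemma 2.2.** *If $N'=\Omega_RN$ is detected, there is a stable rigid object $R\oplus Z$ with $\mathcal K_{R\oplus Z}(N)\subsetneq\mathcal K_R(N)$.*

*Proof.* By (D1), there are a stable rigid $R_1$, a map $g:N'\to R_1$ and a class $\xi'\in\operatorname{Ext}^1(N',N')$ with $g[1]\xi'\ne0$.

Complete a minimal left $\operatorname{add}R$-approximation to a triangle $R_1[-1]\to R^0\to Z\to R_1$. By Lemma 2.1, $Z$ is stable and $R\oplus Z$ is rigid. Since $\operatorname{Ext}^1(N',R^0)=0$, the map $g$ lifts to $Z$. So we may assume that $g:N'\to Z$.

Write $\xi'=\delta h$. The nonzero map $g[1]\delta h:N'\to Z[1]$ does not factor through $u$, since $\operatorname{Ext}^1(R_0,Z)=0$. Hence $g[1]\,\delta\, h\,\delta[-1]\neq0$.

Thus $\xi=h[1]\delta\in\mathcal K_R(N)$ has nonzero composite with $(g[1]\delta)[1]:N[1]\to Z[2]$. By (D1), $\xi\notin\mathcal K_{R\oplus Z}(N)$. ∎

**Lemma 2.3.** *If $N$ is bad, so are $\Omega_RN$ and all shifts of $N$.*

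*Proof.* This is clear for shifts. By Lemma 2.2, $\Omega_RN$ is not detected.

Since $N$ is not detected, $\mathcal K_R(N)=\operatorname{Ext}^1(N,N)$. So $\eta[1]\xi=0$ for all $\eta\in\operatorname{Ext}^1(N,N)$ and $\xi\in\mathcal I_R(N)$, and (D2) gives $\mathcal I_R(N)=0$. By Lemma 2.1, $\Omega_RN$ is not rigid. ∎

**Proof of Theorem A.** Work in $\mathcal T=\underline{\operatorname{mod}}\,\Lambda$. Condition (3) says that there is no bad object. The implication (2)⇒(1) is trivial.

(1)⇒(3). Let $\mathcal C$ be maximal 1-orthogonal and let $N$ be stable. By [I1, 2.2.3 and 2.3], $\mathcal C$ is closed under $F$, and $N$ is the cone of a map $C_1\to C_0$ in $\mathcal C$. Choose a stable $R\in\mathcal C$ with $C_0,C_1\in\operatorname{add}R$. Then $\Omega_RN\in\operatorname{add}R$ is rigid, so $N$ is not bad by Lemma 2.3.

(3)⇒(2). Given $R$ and $N$, choose a stable rigid $R'$ that has $R$ as a summand and minimizes $\dim\mathcal K_{R'}(N)$. By Lemma 2.2, $\Omega_{R'}N$ is not detected, so it is rigid. Thus $R''=R'\oplus\Omega_{R'}N$ is stable and rigid, and $N$ is the cone of a map in $\operatorname{add}R''$. By additivity of minimal approximations, the same holds for each summand of $N$.

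There are only countably many isomorphism classes of objects. Starting from any stable rigid object, apply this enlargement to each stable object in turn. The union is a rigid subcategory $\mathcal U$, closed under sums and summands, such that every object is the cone of a map in $\mathcal U$. Applying this to $X$ and $X[1]$ gives triangles
$$U_1\to U_0\to X\to U_1[1],\qquad X\to U^0\to U^1\to X[1].$$
By rigidity they provide right and left $\mathcal U$-approximations of $X$. The first splits if $\operatorname{Ext}^1(X,\mathcal U)=0$, and the second splits if $\operatorname{Ext}^1(\mathcal U,X)=0$.

Adding projective covers and injective envelopes gives approximations in $\operatorname{mod}\Lambda$. So the preimage of $\mathcal U$ in $\operatorname{mod}\Lambda$ is maximal 1-orthogonal. ∎

## 3. Rigid configurations of subspaces

Until Section 7, $k$ is a prime field.

A *configuration* is a finite-dimensional space $A$ with a finite indexed family of subspaces $A_u$, called its *members*. Let $\varepsilon^2=0$. A *deformation* is a family of free $k[\varepsilon]$-submodules $A_u^\varepsilon\subseteq A[\varepsilon]$, with images $A_u$ in $A$, such that $A_u^\varepsilon\subseteq A_v^\varepsilon$ whenever $A_u\subseteq A_v$.

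A member is *constant* if $A_u^\varepsilon=A_u[\varepsilon]$. The configuration is *rigid* if every deformation becomes constant after an automorphism of $A[\varepsilon]$ that is the identity modulo $\varepsilon$.

If all the subspaces involved are members, then
$$(X+X')^\varepsilon=X^\varepsilon+X'^\varepsilon,\qquad (X\cap X')^\varepsilon\subseteq X^\varepsilon\cap X'^\varepsilon. \tag{3.1}$$
The equality follows from Nakayama's lemma. In particular, sums and intersections of constant members are constant. Whenever we add an expression in $+$ and $\cap$ to a configuration, we also add all its subexpressions.

**Lemma 3.1.** *There is a constant $\kappa$, depending only on $k$, with the following property. For any subspaces $U_1,\dots,U_s\subseteq k^g$ with $s\ge1$, there is a rigid configuration in a space $k^g\oplus A'$ that has at most $\kappa s$ members and includes $U_1,\dots,U_s,A'$ under distinct indices.*

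The point is that the bound does not depend on $g$. The proof uses von Staudt's encoding of arithmetic by incidences.

*Proof.* **Step 1: equations.** Each $U_j$ is defined by linear equations with integer coefficients. Write each equation as an equality of two sums of coordinates. Introduce a coordinate $w_0$ with $w_0+w_0=w_0$, and new coordinates for the partial sums. All equations then have the form $w_a+w_b=w_c$.

Take $I=\{0,1,\dots,g'\}$ large enough, and repeat equations as needed. We obtain maps $\lambda_j,\mu_j,\nu_j:I\to I$ such that $U_j$ is the projection to the coordinates $1,\dots,g$ of
$$\{w\in k^I:w\circ\lambda_j+w\circ\mu_j=w\circ\nu_j\}.$$

**Step 2: operators.** We define a separable commutative algebra $W=k[z]$ containing $k^I$, an algebra endomorphism $\varphi_0$, and a linear operator $\psi$.

* If $k=\mathbb F_p$, let $W=(\mathbb F_{p^t})^I$, where $t\ne p$ is a large prime. It has a single generator $z$, because there are at least $|I|$ monic irreducible polynomials of degree $t$. Put $\varphi_0(w)=w^p$ and $\psi=\varphi_0-1$.
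* If $k=\mathbb Q$, let $W=k^I$ and $z(i)=i$. Put $\varphi_0(w)(i)=w(\max(i-1,0))$ and $\psi=0$. Let $\chi_0$ be the indicator function of $\{0\}$.

In both cases $\ker\psi=k^I$ and $W=\ker\psi\oplus\operatorname{im}\psi$.

Regard elements of $W$ as multiplication operators. Let $\chi$ be the indicator function of $\{1,\dots,g\}$; it commutes with $\psi$. Let $\varphi$ range over $\varphi_0$ and the pullback maps $\lambda_j^*,\mu_j^*,\nu_j^*$, all of which are algebra endomorphisms. Put $z_\varphi=\varphi(z)$ and $\theta_j=\lambda_j^*+\mu_j^*-\nu_j^*$.

These operators satisfy
$$0+0=0,\quad \chi^2=\chi,\quad \chi z=z\chi,\quad z_\varphi z=zz_\varphi,\quad \varphi z=z_\varphi\varphi,\quad \theta_j+\nu_j^*=\lambda_j^*+\mu_j^*.$$
They also satisfy
$$\begin{array}{ll}
z_{\varphi_0}=z^p,\quad \psi+1=\varphi_0 &\text{if }k=\mathbb F_p,\\[2pt]
z_{\varphi_0}+1=z+\chi_0,\quad \chi_0^2=\chi_0,\quad z\chi_0=\chi_0z=0&\text{if }k=\mathbb Q.
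\end{array}$$
Let $\mathcal F$ consist of $0$, $1$, all these operators, and the intermediate terms needed to write each relation in steps $f+f'=f''$ or $f'f=f''$. The numbers of operators and steps are $O(s)$, with constants depending only on $k$.

**Step 3: the configuration.** Let $A=W_1\oplus W_2\oplus W_3$ consist of three copies of $W$, with inclusions $\iota_i$. Put $G_{ij}(f)=\{\iota_iw-\iota_jfw:w\in W\}$. Take as members:

* the $W_i$ and their pairwise sums;
* $G_{12}(f)$, $G_{23}(f)$ and $G_{13}(f)$ for $f\in\mathcal F$;
* the line spanned by $(1_W,-1_W,0)$.

For each step above, and for the identities $1f=f=f1$, add the corresponding one of the expressions
$$G_{13}(f'f)=(G_{12}(f)+G_{23}(f'))\cap(W_1+W_3),$$
$$G_{12}(f+f')=\Big(\big((G_{12}(f)+W_3)\cap(G_{13}(f')+W_2)\big)+G_{23}(1)\Big)\cap(W_1+W_2).$$

**Step 4: rigidity.** Consider a deformation. After a change of basis the $W_i$ are constant. Each $G_{ij}(f)^\varepsilon$ then has the form $G_{ij}(f^\varepsilon_{ij})$. Changing bases in $W_2$ and $W_3$, we arrange that $1^\varepsilon_{12}=1^\varepsilon_{23}=1$.

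By (3.1), the product formula for $1f=f=f1$ shows that $f^\varepsilon_{ij}$ is an operator $f^\varepsilon$ independent of $ij$. The two formulas then show that the $f^\varepsilon$ satisfy all the relations of Step 2. The line lies in $G_{12}(1)$ and in each $G_{12}(\varphi)$. Its deformation therefore gives a vector $v\equiv1_W$ fixed by all $\varphi^\varepsilon$.

By Nakayama's lemma, $v$ is a cyclic vector for $z^\varepsilon$. Thus $k[\varepsilon][z^\varepsilon]$ is a flat deformation of the separable algebra $W$, and so it is trivial. After a simultaneous change of basis in the three copies of $W$, we may assume that $v=1_W$ and that $z^\varepsilon$ is multiplication by a generator $z+\varepsilon y$ of the algebra $W[\varepsilon]$.

Operators commuting with $z^\varepsilon$ are multiplications. So $\chi^\varepsilon$ and $\chi_0^\varepsilon$ are idempotents of $W[\varepsilon]$, hence constant. The relations $\varphi^\varepsilon z^\varepsilon=z_\varphi^\varepsilon\varphi^\varepsilon$ and $\varphi^\varepsilon(1)=1$ show that $\varphi^\varepsilon$ is an algebra endomorphism. It is constant because $W$ is separable. Hence $z_\varphi^\varepsilon=\varphi(z)+\varepsilon\varphi(y)$.

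In characteristic $p$, the relation $z_{\varphi_0}=z^p$ now gives $y^p=0$. In characteristic $0$, the relations give $\varphi_0(y)=y$ and $y(0)=0$. In both cases $y=0$. So all the operators are constant, and hence so are all the members.

**Step 5: the given subspaces.** Identify $W$ with $W_1$. For $f\in\mathcal F$ we have
$$\ker f=G_{12}(f)\cap W_1,\qquad \operatorname{im}f=\big(((G_{12}(f)+W_1)\cap W_2)+G_{12}(1)\big)\cap W_1.$$
We may therefore add, without losing rigidity, the expressions
$$U_j=((\ker\theta_j\cap\ker\psi)+\ker\chi)\cap\operatorname{im}\chi,\qquad A'=\ker\chi+\operatorname{im}\psi+W_2+W_3.$$
Here $A'$ is a complement of $k^g=\operatorname{im}\chi\cap\ker\psi$. The total number of members is $O(s)$. ∎

## 4. Graded modules over a Fermat hypersurface

Fix a prime $q\ge\max(13,2\kappa)$, and put $n=q^2$. Let
$$S=k[x_1,\dots,x_n]/(x_1^n+\dots+x_n^n),\qquad L=\langle\vec x_1,\dots,\vec x_n,c\mid n\vec x_i=c\rangle.$$
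Grade $S$ by the abelian group $L$, with $x_i$ in degree $\vec x_i$. Define $\deg:L\to\mathbb Z$ by $\deg\vec x_i=1$; its fibres are finite. For $\alpha\in\mathbb Z^n$ we also write $\alpha$ for $\sum\alpha_i\vec x_i$.

Put $\ell_i=x_i^n$. The $\ell_i$ generate a polynomial subring $\Pi$ in $n-1$ variables, their only relation being $\sum\ell_i=0$. Each element of $L$ is uniquely of the form $jc+\alpha$ with $0\le\alpha_i<n$, and
$$S_{jc+\alpha}=x^\alpha\Pi_j. \tag{4.1}$$

For finite $H\subset L$, an *$H$-module* is a finite-dimensional representation of the linear category with objects $H$ and morphism spaces $S_{b'-b}$ from $b$ to $b'$. A finitely generated graded module $M$ restricts to an $H$-module $M|_H$.

Identify $\{1,\dots,n\}$ with $\mathbb F_q^2$, and call the graph of a polynomial of degree at most $4$ a *block*. There are $q^5$ blocks. Each has $q$ elements, and two distinct blocks share at most $4$. (This is the Kautz–Singleton construction of cover-free families.)

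Write $\mathbf 1_\rho$ for the indicator vector of a set $\rho$, $\mathbf 1_i$ for a unit vector, and $\vee$ for the coordinatewise maximum. Fix distinct blocks $\rho(i,h)$ for $1\le i\le n$ and $1\le h<n$. For $a\in\mathbb Zc$, put
$$\alpha(i,h)=\mathbf 1_{\rho(i,h)}\vee h\mathbf 1_i,\qquad Y_a=\{a,\ a+c\}\cup\{a-\alpha(i,h)\}_{i,h}.$$
The vectors $\alpha(i,h)$ are pairwise incomparable. By (4.1), $Y_a$-modules are the representations of a quiver *without relations*. It has $n-1$ arrows $a\to a+c$, and one arrow $a-\alpha(i,h)\to a$ for each $(i,h)$.

The first lemma says that this quiver sees extensions. It adapts the familiar description of sheaves by Kronecker modules, as used by Álvarez-Cónsul and King.

**Lemma 4.1.** *Let $M$ be the kernel of a map between finitely generated graded free $S$-modules. Let $0\to M\to E\xrightarrow{p}M$ be exact, with $p$ surjective in large degrees. Suppose that $p$ has no graded $S$-linear section over any truncation $M_{\deg\ge d}$. Then $p|_{Y_a}$ has no section, for $a=jc$ with $j\gg0$.*

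*Proof.* Take $j$ so large that the following hold; this is possible by Castelnuovo–Mumford regularity.

* The $\Pi$-module $M'=\bigoplus_{l\ge0}M_{a+lc}$ is generated by $M_a$, with linear relations.
* For each $\alpha=\alpha(i,h)$, the $\Pi$-module $\bigoplus_{l\ge0}M_{a-\alpha+lc}$ is generated by $M_{a-\alpha}$.

Suppose that $\sigma$ is a section of $p|_{Y_a}$. By the first condition, its components at $a$ and $a+c$ extend to a $\Pi$-linear section $M'\to E$.

Put $x=x_1\cdots x_n$, which acts injectively on $M$ and $E$. Since $S[x^{-1}]$ has a unit in every degree, $M[x^{-1}]=S[x^{-1}]\otimes_\Pi M'$. We obtain a graded $S$-linear section $\tilde\sigma:M[x^{-1}]\to E[x^{-1}]$. It agrees with $\sigma$ on each $M_{a-\alpha(i,h)}$, because both commute with multiplication by $x^{\alpha(i,h)}$.

Let the subscript $(i)$ denote inversion of all $x_l$ with $l\neq i$. The $i$-th coordinates of $0,\alpha(i,1),\dots,\alpha(i,n-1)$ cover all residues modulo $n$. Hence $M_{(i)}$ is generated over $S_{(i)}$ by $M_a$ and the spaces $M_{a-\alpha(i,h)}$. It follows that $\tilde\sigma(M_{(i)})\subseteq E_{(i)}$.

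By (4.1) and unique factorization in $\Pi$, we have $\bigcap_iS_{(i)}=S$. Since $M$ is the kernel of a map of free modules, also $\bigcap_iM_{(i)}=M$.

Now let $y\in M$ have large degree, and lift it to $\tilde y\in E$. Then $\tilde\sigma(y)-\tilde y$ lies in the kernel $M_{(i)}$ of $p_{(i)}$ for every $i$. So it lies in $M$, and $\tilde\sigma(y)\in E$. Thus $\tilde\sigma$ is a section over a truncation of $M$, a contradiction. ∎

**Lemma 4.2.** *Let $M$ be a graded submodule of a finitely generated graded free module, and let $a\in\mathbb Zc$ with $M_a\ne0$. There is a finite-dimensional graded $S$-module $K$ such that:*

1. *$\operatorname{Ext}^1(K,K)=0$ in the category of graded modules;*
2. *$K_b=0$ for $\deg b<\deg a-n^2$;*
3. *$M|_{Y_a}$ is a direct summand of $K|_{Y_a}$.*

*Proof.* **Step 1: two configurations.** Put $V_0=M_a$ and $V_1=M_{a+c}$, and let $t_i:V_0\to V_1$ be multiplication by $\ell_i$. Since $M$ is torsion-free over $\Pi$, each $t_i$ is injective, and $\sum t_i=0$ is their only linear relation. Multiplication by $x^{\alpha(i,h)}$ identifies $M_{a-\alpha(i,h)}$ with a subspace $U_{i,h}\subseteq V_0$.

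Choose a basis $y_1,y_2,\dots$ of $C_0=V_0$, and put
$$C_1=\langle y_1,y_3,\dots\rangle,\qquad C_2=\langle y_2,y_4,\dots\rangle,$$
$$C_3=\langle y_1+y_2,\ y_3+y_4,\dots\rangle,\qquad C_4=\langle y_2+y_3,\ y_4+y_5,\dots\rangle.$$
Only scalars preserve these four subspaces. Indeed, successive sums and intersections, starting from either end of the basis, produce all $\langle y_l,y_{l+2},\dots\rangle$ and all $\langle y_l,y_{l-2},\dots\rangle$. So an endomorphism preserving the four subspaces is diagonal, and $C_3,C_4$ force its entries to agree.

Lemma 3.1 gives a rigid configuration $(A_u)$ in a space $A=V_0\oplus C_5$. It includes $C_0,\dots,C_5$ and the $U_{i,h}$, under distinct indices $u_0,\dots,u_5$ and $u_{i,h}$. Extend each $t_i$ by zero on $C_5$.

Lemma 3.1 also gives a rigid configuration $(B_v)$ in a space $B\supseteq V_1$. It includes the subspaces $t_i(C_j)$, for $1\le i\le n$ and $0\le j\le5$, under distinct indices $v_{i,j}$. By the choice of the $C_j$:

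$(*)$ *A linear map $t':A\to B$ with $t'(C_j)\subseteq t_i(C_j)$ for $0\le j\le5$ is a scalar multiple of $t_i$.*

**Step 2: placing the configurations in $L$.** The two index sets, taken disjoint, have at most $2\kappa n^2\le q^5$ elements in total. Assign distinct blocks $\rho(w)$ to all indices $w$, with $\rho(u_{i,h})=\rho(i,h)$. Put $\gamma(w)=\mathbf 1_{\rho(w)}$, except that
$$\gamma(u_{i,h})=\alpha(i,h),\qquad \gamma(v_{i,j})=\mathbf 1_{\rho(v_{i,j})}\vee2\cdot\mathbf 1_i.$$
Define two sets of vectors, allowing $u=u'$ and $v=v'$.

* The *$A$-labels* are $0$, all $\gamma(u)\vee\gamma(u')$, and the *mixed labels* $\gamma(u_j)\vee\mathbf 1_{\rho(v_{i,j})}$.
* The *$B$-labels* are $0$ and all $\gamma(v)\vee\gamma(v')$.

The at most two indices used to define a label are its *owners*. If $w$ is not an owner of $\alpha$, then at least $q-4-4-2\ge2$ elements of $\rho(w)$ lie outside the support of $\alpha$. Hence:

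$(**)$ *If labels $\alpha,\beta$ satisfy $\beta\le\alpha$ in all but at most one coordinate, then every owner of $\beta$ is an owner of $\alpha$.*

In particular a label determines its owners. For an $A$-label $\alpha$, let $A_\alpha$ be the intersection of the $A_u$ over its owners $u$ from the first configuration. Define $B_\beta$ similarly for $B$-labels. The label $0$ gives the whole space.

Let $H$ consist of the elements $a-\alpha$ for $A$-labels $\alpha$, and $a+c-\beta$ for $B$-labels $\beta$. Then $Y_a\subseteq H$. Place $A_\alpha$ at $a-\alpha$ and $B_\beta$ at $a+c-\beta$. By (4.1), the morphism spaces of $H$ are spanned by the following monomials, which we let act as shown.

| Monomial | Condition | Action |
|---|---|---|
| $x^{\alpha-\alpha'}$ | $\alpha'\le\alpha$ | inclusion $A_\alpha\to A_{\alpha'}$ |
| $x^{\beta-\beta'}$ | $\beta'\le\beta$ | inclusion $B_\beta\to B_{\beta'}$ |
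| $x^{\alpha-\beta+n\mathbf 1_i}$ | $\beta\le\alpha+n\mathbf 1_i$ | $t_i:A_\alpha\to B_\beta$ |

The inclusions exist by $(**)$. In the third row, suppose $\beta\ne0$. Then $(**)$ forces $\alpha$ to be the mixed label of some $v_{i',j}$, and $\beta=\gamma(v_{i',j})$. Since $\beta_{i'}=2>\alpha_{i'}$, the condition holds exactly when $i=i'$. The required map is then $t_i:C_j\to t_i(C_j)$.

These actions respect composition. The only linear relations among parallel monomials are those given by $\sum\ell_i=0$, and $\sum t_i=0$. So we have defined an $H$-module $K_H$. Its restriction to $Y_a$ is the direct sum of $M|_{Y_a}$ and simple modules at $a$ and $a+c$.

**Step 3: rigidity.** View a self-extension of $K_H$ as a representation on free $k[\varepsilon]$-modules reducing to $K_H$. The inclusions remain injective, so all spaces become submodules of $A[\varepsilon]$ or $B[\varepsilon]$.

Suppose $A_u\subseteq A_{u'}$. The submodule with label $\gamma(u)\vee\gamma(u')$ lies in both $A_u^\varepsilon$ and $A_{u'}^\varepsilon$, and it equals the former by rank. So $A_u^\varepsilon\subseteq A_{u'}^\varepsilon$, and the same argument applies to $B$.

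We thus have deformations of the two rigid configurations, and may assume that they are constant. The submodules at all other labels are then constant too, by containment and rank.

Write the action of $\ell_i$ from $a$ to $a+c$ as $t_i+\varepsilon t_i'$. The mixed labels give $t_i'(C_j)\subseteq t_i(C_j)$, so $t'_i=\lambda_it_i$ by $(*)$. Since $\sum t_i'=0$, all $\lambda_i$ equal one scalar $\lambda$. Multiplying $B[\varepsilon]$ by $1-\varepsilon\lambda$ trivializes the extension. So $K_H$ is rigid.

**Step 4: extension to a graded module.** Put $J=\{b\in L:\deg a-n^2\le\deg b\le\deg a+n\}$, a finite set containing $H$. The $J$-modules are exactly the finite-dimensional graded modules supported in $J$.

Let $K$ be the $J$-module induced from $K_H$. Then $K|_H=K_H$, and induction is left adjoint to restriction. A self-extension of $K$ is supported in $J$ and splits on $H$. By adjunction it splits. ∎

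## 5. The algebra

Put
$$r=n-2,\qquad e=r-2,\qquad m=ne,\qquad P=m(r+1),\qquad \omega=c-\textstyle\sum_i\vec x_i.$$
Then $\deg\omega=0$ and $n\omega=0$.

Let $\operatorname{coh}\mathbb X$ be the category of finitely generated graded $S$-modules modulo finite-dimensional ones. Let $\mathcal O(b)$ be the image of $S(b)$, and put $\mathcal D=D^b(\operatorname{coh}\mathbb X)$. Here $\mathbb X$ is a Geigle–Lenzing projective space. We use the following facts from [HIMO].

* **(S1)** $\operatorname{coh}\mathbb X$ has global dimension $r$, and $\mathcal D$ has Serre functor $\mathbb S=(\omega)[r]$.
* **(S2)** $\operatorname{Hom}(\mathcal O(b),\mathcal O(b'))=S_{b'-b}$, and $\operatorname{Ext}^i(\mathcal O(b),\mathcal O(b'))=0$ for $0<i<r$.
* **(S3)** (Serre's theorems.) Let $M$ be a finitely generated graded module with image $\widetilde M$. For $\deg b\gg0$, we have $M_b\cong\operatorname{Hom}(\mathcal O(-b),\widetilde M)$ and $\operatorname{Ext}^{>0}(\mathcal O(-b),\widetilde M)=0$.
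* **(S4)** $\bigoplus_{0\le b\le rc}\mathcal O(b)$ is a tilting bundle, where $b\le b'$ means $S_{b'-b}\neq0$. Its endomorphism algebra $\Gamma$ has finite global dimension.

Let $T(\Gamma)=\Gamma\ltimes D\Gamma$ be the trivial extension, with its usual grading. **Our algebra is the $m$-fold trivial extension $\Lambda=T_m(\Gamma)$.** It is finite-dimensional and self-injective, and its modules are the $\mathbb Z/m$-graded $T(\Gamma)$-modules. Put $\mathcal T=\underline{\operatorname{mod}}\,\Lambda$.

By (S1), $\mathbb S^n\cong[nr]$ on $\mathcal D$, so $\Gamma$ is fractionally Calabi–Yau. Over a perfect field, the $m$-fold trivial extension of a fractionally Calabi–Yau algebra of finite global dimension is periodic [CDIM, Theorem 1.3]. The Nakayama functor $\nu$ of $\Lambda$ is a grading shift and has finite order. Hence all orbits of $\tau_2=\nu\Omega^3$ are finite, and Section 2 applies to $\mathcal T$.

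Happel's equivalence identifies $\mathcal D$ with $\underline{\operatorname{mod}}^{\mathbb Z}T(\Gamma)$, and $\mathbb S[1]$ with the grading shift (see [H] and [CDIM, §2.3]). Note that $(\mathbb S[1])^m\cong[P]$. Reducing the grading modulo $m$ therefore gives a triangle functor $\pi:\mathcal D\to\mathcal T$ with $\pi\circ[P]\cong\pi$ and
$$\operatorname{Hom}_{\mathcal T}(\pi G,\pi G')=\bigoplus_{j\in\mathbb Z}\operatorname{Hom}_{\mathcal D}(G,G'[jP]). \tag{5.1}$$
The functor $\pi$ commutes with $F$, which on $\mathcal D$ is $(\omega)[e]$. Its image contains all simple modules, so it generates $\mathcal T$ as a thick subcategory.

Put $O_b=\pi\mathcal O(-b)$. By (5.1) and (S2),
$$\operatorname{Hom}(O_b,O_{b'})=S_{b-b'},\qquad \operatorname{Hom}(O_b,O_{b'}[i])=0\ \text{ unless } i\equiv0\text{ or }r\pmod P. \tag{5.2}$$
Twisting the tilting bundle shows that, for every $d$, finitely many $O_b$ with $\deg b\ge d$ generate $\mathcal T$ as a thick subcategory.

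### Cohomology sheaves

For $N\in\mathcal T$, consider the graded $S$-modules
$$H^i(N)=\bigoplus_{\deg b\ge0}\operatorname{Hom}(O_b,N[i]).$$
They are finitely generated when $N=O_{b'}$, by (5.1), (S1) and (S2). Since these objects generate $\mathcal T$ and $S$ is noetherian, they are finitely generated for all $N$.

Let $\mathcal H^i(N)\in\operatorname{coh}\mathbb X$ be the image of $H^i(N)$. This defines a cohomological functor, which is $P$-periodic in $i$. We have $\mathcal H^i(O_b)=\mathcal O(-b)$ if $P\mid i$, and $\mathcal H^i(O_b)=0$ otherwise. Write $\mathcal H=(\mathcal H^i)_{0\le i<P}$, with values in $(\operatorname{coh}\mathbb X)^P$.

Call $Q\in\mathcal T$ *$d$-free* if it is a finite sum of shifts of objects $O_b$ with $\deg b\ge d$. Fix $N$. By (S3), if $d$ is large enough, then every $d$-free $Q$ satisfies
$$\operatorname{Hom}(Q,N)\xrightarrow{\ \sim\ }\operatorname{Hom}(\mathcal HQ,\mathcal HN),\qquad \operatorname{Ext}^{>0}(\mathcal HQ,\mathcal HN)=0. \tag{5.3}$$
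The same $d$ works for all shifts of $N$.

A *$d$-resolution* of $N=N_0$ is a sequence of triangles
$$N_{s+1}\to Q_s\to N_s\xrightarrow{\delta_s}N_{s+1}[1]\qquad(s\ge0)$$
with $Q_s$ $d$-free and $\mathcal HQ_s\to\mathcal HN_s$ an epimorphism. These exist for every $d$, by finite generation. Write $\delta^{(s)}:N\to N_s[s]$ for the composite of the first $s$ connecting maps.

Call a morphism $f$ a *ghost* if $\mathcal Hf=0$. Each $\delta_s$ is a ghost. The next proof is a standard Adams resolution argument.

**Lemma 5.1.** *Every composite of $r+1$ ghosts is zero.*

*Proof.* Let $f:N\to X_1\to\dots\to X_{r+1}=X$ be such a composite. Choose $d$ so that (5.3) holds for all $X_j$. Choose a $d$-free generator $G$ of $\mathcal T$. Take a $d$-resolution of $N$ in which every map from a shift of $G$ to $N_s$ lifts to $Q_s$; this is possible because $G[P]\cong G$.

The maps $\delta_s$ then vanish on all shifts of $G$. Since $N$ lies in the thick subcategory generated by $G$, the usual ghost lemma gives $\delta^{(s)}=0$ for $s\gg0$.

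By (5.3), a ghost $N_j[j]\to X_{j+1}$ vanishes on $Q_j[j]$, so it factors through $\delta_j[j]$. Inductively, $f$ factors through $\delta^{(r+1)}$.

Suppose $f=g[s]\delta^{(s)}$ with $s>r$ and $g:N_s\to X'=X[-s]$. Dimension shifting, using (5.3), gives
$$\operatorname{Ext}^1(\mathcal HN_{s-1},\mathcal HX')\cong\operatorname{Ext}^s(\mathcal HN,\mathcal HX')=0.$$
So $\mathcal Hg$ extends to $\mathcal HQ_{s-1}$. By (5.3), the extension comes from a map $Q_{s-1}\to X'$.

Subtracting the restriction of this map from $g$ leaves $f$ unchanged and makes $g$ a ghost. Then $g$ factors through $\delta_s$, so $f$ factors through $\delta^{(s+1)}$. Repeating this gives $f=0$. ∎

## 6. Every non-rigid stable object is detected

**Proposition 6.1.** *The category $\mathcal T=\underline{\operatorname{mod}}\,\Lambda$ has no bad object.*

*Proof.* Suppose that $N$ is bad. By Lemma 2.3, we may replace $N$ by a shift, or by $\Omega_RN$ for any stable rigid $R$.

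**Step 1: concentrating the cohomology.** Fix a residue $i_0$ modulo $e$. Let $R$ be the sum of the $O_b[-i]$ with $i\equiv i_0\pmod e$, $0\le i<P$ and $0\le\deg b\le d$.

This object is stable, because $\deg\omega=0$. It is rigid by (5.2), because $e\mid P$ and $1\not\equiv0,r\pmod e$. For large $d$, the approximation $R_0\to N$ is an epimorphism on $\mathcal H^i$ for all $i\equiv i_0$.

By the long exact sequence, its cone $(\Omega_RN)[1]$ has $\mathcal H^i=0$ for $i\equiv i_0$. It has the same $\mathcal H^i$ as $N$ for $i\not\equiv i_0,i_0-1$. Perform this replacement for $i_0=e-1,e-2,\dots,1$ in turn. Then $N$ is *concentrated*, meaning that $\mathcal H^iN=0$ unless $e\mid i$.

Now apply $\Omega_R$ twice more, each time with $i_0=0$ and $d$ large. The object $N$ stays concentrated, and each $\mathcal H^iN$ becomes the kernel of a map between finite sums of line bundles $\mathcal O(b)$.

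**Step 2: a non-split extension of sheaves.** For $\xi\in\operatorname{Ext}^1(N,N)$, form a triangle $N\to N_\xi\to N\xrightarrow{\xi}N[1]$. Since $N$ is concentrated, so is $N_\xi$, and we get exact sequences
$$0\to\mathcal H^iN\to\mathcal H^iN_\xi\to\mathcal H^iN\to0. \tag{6.1}$$
We claim that (6.1) is non-split for some $\xi$ and $i$.

Suppose they all split. Take a $d$-resolution of $N$, with $d$ large and all $Q_s$ concentrated. Any $\xi$ vanishes on $Q_0$ by (5.3), so $\xi=g[1]\delta_0$ for some $g:N_1\to N$.

The sequences (6.1) form the pushout of $0\to\mathcal HN_1\to\mathcal HQ_0\to\mathcal HN\to0$ along $\mathcal Hg$. As they split, $\mathcal Hg$ extends to $\mathcal HQ_0$. As in Lemma 5.1, we may then assume that $g$ is a ghost, so that it factors through $N_2[1]$.

For $2\le s\le e$ we have $\operatorname{Hom}(Q_s[s-1],N)=0$, by (5.3) and concentration. Hence $g$ factors successively through $N_3[2],\dots,N_{e+1}[e]$. So every $\xi$ is a composite of $e+1$ ghosts.

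Since $2(e+1)\ge r+1$, Lemma 5.1 gives $\eta[1]\xi=0$ for all $\xi,\eta\in\operatorname{Ext}^1(N,N)$. By (D2), $N$ is rigid. This contradiction proves the claim.

Fix such a $\xi$. After shifting by a multiple of $e$, assume that (6.1) is non-split for $i=0$.

**Step 3: two complexes.** Put
$$M=\bigoplus_{b\in L}\operatorname{Hom}(\mathcal O(-b),\mathcal H^0N),\qquad E=\bigoplus_{b\in L}\operatorname{Hom}(\mathcal O(-b),\mathcal H^0N_\xi).$$
By Steps 1 and 2, the sequence $0\to M\to E\to M$ satisfies the hypotheses of Lemma 4.1. Choose $a\in\mathbb Zc$ so large that, with $Y=Y_a$, the following hold.

* $M_a\neq0$, and $E|_Y\to M|_Y$ has no section.
* For $\deg b\ge\deg a-n^2$, we have $\operatorname{Hom}(O_b,N)=M_b$ and $\operatorname{Hom}(O_b,N_\xi)=E_b$.
* For the same $b$, we have $\operatorname{Hom}(O_b,N[\pm1])=0=\operatorname{Hom}(O_b,N_\xi[\pm1])$.

Put $V=M|_Y$. Since $Y$ gives a quiver without relations, $V$ has a projective resolution of length at most one. Replace the projective at each vertex $b$ by $S(-b)$. This gives a complex $Z=(P_1\to P_0)$ of graded free modules in cohomological degrees $-1,0$. For every graded module $G$,
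$$H^j\operatorname{Hom}_S(Z,G)=\operatorname{Ext}^j_Y(V,G|_Y).$$

Let $K$ be given by Lemma 4.2. Let $Q=(Q_2\to Q_1\to Q_0)$ be the first three terms of its minimal graded free resolution, in cohomological degrees $-2,-1,0$.

Regard $Z$ and $Q$ as objects of $\mathcal D$. All their terms are sums of $\mathcal O(-b)$ with $\deg b\ge\deg a-n^2$. We establish four properties.

**(a)** *There is a map $f:\pi Z\to N$ with $\xi f\neq0$.*

By the choice of $a$, we have $\operatorname{Hom}(\pi Z,N)=\operatorname{Hom}_Y(V,M|_Y)$ and $\operatorname{Hom}(\pi Z,N_\xi)=\operatorname{Hom}_Y(V,E|_Y)$. The map $f$ corresponding to $1_V$ does not lift to $N_\xi$.

**(b)** $\operatorname{Hom}(\pi Q,N[1])=0$.

Since $\operatorname{Hom}(\pi Q_0,N[1])=0=\operatorname{Hom}(\pi Q_2,N[-1])$, this group is the middle cohomology of
$$\operatorname{Hom}(Q_0,\mathcal H^0N)\to\operatorname{Hom}(Q_1,\mathcal H^0N)\to\operatorname{Hom}(Q_2,\mathcal H^0N).$$
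As $K$ is finite-dimensional, $Q_2\to Q_1\to Q_0\to0$ is exact in $\operatorname{coh}\mathbb X$. So this cohomology vanishes.

**(c)** *$\operatorname{Hom}_{\mathcal D}(Q,Q[1])=0$, and there is a map $g:Z\to Q$ for which $g_*:\operatorname{Hom}_{\mathcal D}(Z,Z[1])\to\operatorname{Hom}_{\mathcal D}(Z,Q[1])$ is injective.*

By (S2), and since $r\ge5$, these groups can be computed in the homotopy category of graded free modules. The cone of $Q\to K$ has cohomology only in degree $-3$. Hence
$$\operatorname{Hom}(Q,Q[1])=\operatorname{Ext}^1(K,K)=0,\qquad \operatorname{Hom}(Z,Q[j])=\operatorname{Ext}^j_Y(V,K|_Y)\quad(j=0,1).$$
Also $\operatorname{Hom}(Z,Z[1])=\operatorname{Ext}^1_Y(V,V)$. Let $g$ correspond to the split inclusion $V\to K|_Y$.

**(d)** *For $G,G'\in\{Z,Q\}$, the group $\operatorname{Hom}_{\mathcal D}(G,F^iG'[1])$ vanishes unless $i=0$ or $1$. For $i=1$ it is naturally dual to $\operatorname{Hom}_{\mathcal D}(G',G[1])$.*

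We have $F^iG'[1]=G'(i\omega)[1+ie]$. By (S1), a nonzero map requires $-2\le1+ie\le r+2=e+4$, which forces $i\in\{0,1\}$. The second assertion is Serre duality.

**Step 4: a rigid object detecting $\xi$.** Put $t=n(r+1)$, so that $F^t\cong[P]$ on $\mathcal D$. The objects
$$\widehat Z=\bigoplus_{i=0}^{t-1}\pi F^iZ,\qquad R=\bigoplus_{i=0}^{t-1}\pi F^iQ$$
are stable. By (5.1), (c) and (d), $R$ is rigid. Complete a minimal left $\operatorname{add}R$-approximation to a triangle
$$Z'\xrightarrow{u}\widehat Z\to R^0\to Z'[1].$$
By Lemma 2.1, $Z'$ is stable. We claim that it is rigid.

Let $\eta:\widehat Z\to\widehat Z[1]$ satisfy $h[1]\eta=0$ for all $h:\widehat Z\to R$. By the second formula of Lemma 2.1, it suffices to show that $\eta$ factors through $\operatorname{add}R$. By (5.1) and (d), each matrix component of $\eta$ comes from a map of one of two kinds:
$$F^iZ\to F^iZ[1]\qquad\text{or}\qquad F^iZ\to F^{i+1}Z[1].$$
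A component of the first kind is killed by $(F^ig)[1]$, so it is zero by (c).

For the second kind, dualize the injection in (c). We find that
$$g^*:\operatorname{Hom}_{\mathcal D}(Q,FZ[1])\to\operatorname{Hom}_{\mathcal D}(Z,FZ[1])$$
is surjective. So each component of the second kind factors through $F^iQ$. This proves the claim.

Finally, extend the map $f$ of (a) by zero to $\hat f:\widehat Z\to N$, so that $\xi\hat f\neq0$. Since $N$ is stable, (b) gives $\operatorname{Hom}(R,N[1])=0$. Thus $\xi\hat f$ does not factor through $R^0$, and therefore $\xi\hat fu\ne0$.

So the stable rigid object $Z'$ detects $N$, a contradiction. ∎

## 7. Proof of Theorem B

First let $k$ be a prime field, and let $\Lambda$ be the algebra of Section 5. By Proposition 6.1 and Theorem A, every stable rigid module lies in a maximal 1-orthogonal subcategory.

**Each such subcategory is infinite.** We use Iyama's tilting argument [I2]. Write $|X|$ for the number of non-isomorphic indecomposable summands of $X$.

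Suppose that $\operatorname{add}G$ is maximal 1-orthogonal, and let $X$ be a rigid module. By [I1, 2.2.3], there is an exact sequence $0\to G_1\to G_0\to X\to0$ with $G_0,G_1\in\operatorname{add}G$. It remains exact under $\operatorname{Hom}(G,-)$, and this functor is fully faithful because $G$ is a generator.

So the $\operatorname{End}(G)$-module $\operatorname{Hom}(G,X)$ has projective dimension at most one. Its group of self-extensions is
$$\operatorname{coker}\big(\operatorname{Hom}(G_0,X)\to\operatorname{Hom}(G_1,X)\big)\subseteq\operatorname{Ext}^1(X,X)=0.$$
By Bongartz's lemma it is a summand of a tilting module, so $|X|\le|G|$.

However, by (5.2) the objects $O_b$, for $b\in L$, are indecomposable and pairwise non-isomorphic, and every finite sum of them is rigid. So no such $G$ exists. The assertion about 2-almost split sequences now follows from [I1, 3.3.1].

**There are $2^{\aleph_0}$ of them.** Let $R\in\mathcal T$ be stable and rigid. It lies in an infinite maximal 1-orthogonal subcategory. So there is a stable $Z\notin\operatorname{add}R$ with $R\oplus Z$ rigid.

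By Lemma 2.1, $R\oplus\Omega_RZ$ is also stable and rigid. The connecting map $Z\to(\Omega_RZ)[1]$ is nonzero, so no rigid subcategory contains both enlargements of $R$.

In the proof of (3)⇒(2) in Theorem A, choose one of two such enlargements before each step. Different sequences of choices give different subcategories, so there are at least $2^{\aleph_0}$. There are no more, since there are only countably many modules up to isomorphism.

**Algebraic extensions.** Let $k'/k$ be algebraic, hence separable, and put $\Lambda'=\Lambda\otimes_kk'$. For a maximal 1-orthogonal $\mathcal C\subseteq\operatorname{mod}\Lambda$, the subcategory $\mathcal C'=\operatorname{add}(\mathcal C\otimes_kk')$ is rigid.

Any $X'\in\operatorname{mod}\Lambda'$ is defined over a finite extension of $k$. By separability, it is a summand of $X\otimes_kk'$ for some $X\in\operatorname{mod}\Lambda$. Take exact sequences
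$$0\to C_1\to C_0\to X\to0,\qquad 0\to X\to C^0\to C^1\to0$$
with $C_i,C^i\in\mathcal C$, and extend scalars. They give right and left $\mathcal C'$-approximations of $X\otimes_kk'$, and hence of $X'$.

If $\operatorname{Ext}^1(X',\mathcal C')=0$, the split inclusion $X'\to X\otimes_kk'$ lifts to $C_0\otimes_kk'$, so $X'\in\mathcal C'$. The other orthogonality condition is dual. Thus $\mathcal C'$ is maximal 1-orthogonal.

Nonzero extension groups stay nonzero under base change, so the subcategories constructed above remain distinct. The rigid family $(O_b)$ also survives base change. Hence the tilting argument shows that every maximal 1-orthogonal subcategory of $\operatorname{mod}\Lambda'$ is infinite. ∎
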